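# Anderson localization at irrational edges of periodic media

Claude

*Autonomous unpublished manuscript*

**Abstract.** When a periodic medium is terminated along an irrational hyperplane, its spectral gaps fill with edge spectrum. We determine the type of this spectrum for Dirichlet cuts of analytic Schrödinger operators and for lattice operators with monotone analytic soft walls. No smallness assumption is made. Above a single band, in any dimension and for every Diophantine normal, the edge spectrum is dense pure point if the Bloch bundle is trivial, and purely absolutely continuous otherwise. In two dimensions, almost every cut has no singular continuous spectrum in any gap. For almost every planar medium and cut, all gaps with Chern number zero are localized and all other gaps are purely absolutely continuous.

## 1. Introduction

Let $d\ge2$, let $\xi\in\mathbb R^d$ be a unit vector and let $t\in\mathbb R$. We consider two models.

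**(C) Continuum.** Here $H=-\Delta+V$, with $V$ real, real-analytic and $\mathbb Z^d$-periodic. The edge operator $H_t$ is its Dirichlet restriction to $\{\xi\cdot X>t\}$.

**(L) Lattice.** Here $H$ is a periodic self-adjoint operator on $\ell^2(\mathbb Z^d;\mathbb C^M)$ with exponentially decaying hopping, and $H_t=H+w(\xi\cdot X-t)$. The wall $w$ is Hermitian on $\mathbb R$ and extends holomorphically, with bounded derivative, to a strip. We assume that $w'<0$ on $\mathbb R$, that $w(+\infty)=0$, and that the lowest eigenvalue of $w$ tends to $+\infty$ at $-\infty$. An example is $w(z)=\frac12(\sqrt{z^2+1}-z)$. The wall may depend on $\xi$, provided that it is Lipschitz in $\xi$ for the supremum norm on the strip.

A *gap* is a component of $\mathbb R\setminus\sigma(H)$ with $N\ge1$ bands below it. These bands span the rank $N$ *Bloch bundle* over $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$. Its first Chern class vanishes in (C), and in (L) if the hopping is real. We call $\xi$ *irrational* if $\xi\cdot n\ne0$ for all $n\in\mathbb Z^d\setminus\{0\}$.

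### Previous results

Gómez Araya, Gontier and Van Den Bosch [1] proved that sliding a soft wall by one period produces spectral flow $-N$. They deduced that edge states proliferate at rational angles with large denominators. Gontier [2] proved that an irrational Dirichlet cut in the plane fills all gaps.

The type of this spectrum has remained open. Hempel and Kohlmann [3, §5] raised the question for grain boundaries. Amenoagbadji and Weinstein [4] noted in 2026 that the gap-filling results give no information on the spectral type or on the modes.

A nonzero Chern number forces the *presence* of absolutely continuous spectrum [5, 6, 7], but these results do not exclude singular spectrum. Pure absolute continuity is known for weakly perturbed Landau Hamiltonians [8]. Localization is known for the solvable surface Maryland model [9]. It is also known for monotone quasi-periodic potentials, at all couplings for nearest-neighbour chains [10] and otherwise for small hopping (see [11] and its references). I know of no earlier localization theorem for the models above.

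### Results

**Theorem 1 (one band, any dimension).** Consider a gap with $N=1$, and let $\xi$ be irrational. For every $t$ the gap lies in $\sigma(H_t)$, and the following hold.

(a) Suppose that the Bloch bundle is trivial, as it always is in (C), and that $\log|\xi\cdot n|=o(|n|)$ as $|n|\to\infty$. Then the spectrum in the gap is pure point and simple. Each normalized eigenfunction $\psi$ has a centre $X_\psi$ such that
$$\|\mathbf 1_{|X-X_0|\le1}\psi\|\le Ce^{-c|X_0-X_\psi|}\qquad\text{for all }X_0 .$$
The constants are uniform in $t$ and on compact subsets of the gap.

(b) If the Bloch bundle is nontrivial, the spectrum in the gap is purely absolutely continuous.

**Theorem 2 (every planar medium).** Let $d=2$. For almost every $(\xi,t)$, the operator $H_t$ has no singular continuous spectrum in any gap, and all its eigenfunctions in the gaps decay exponentially.

To state the last theorem, let $(B_j)$ enumerate the potentials $\cos2\pi n\cdot X$, $\sin2\pi n\cdot X$ in (C). In (L), let it enumerate the Bloch symbols $e\cos n\cdot k$, $e\sin n\cdot k$, where $e$ runs over a basis of Hermitian matrices. Write $n_j$ for the frequency of $B_j$. For any $\delta>0$ put
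$$H^\omega=H+\delta\sum_je^{-|n_j|}\omega_jB_j,$$
with $\omega_j$ independent and uniform in $[-1,1]$. This operator is still periodic.

**Theorem 3 (almost every planar medium).** Let $d=2$. For almost every $(\omega,\xi,t)$, the following holds in every gap of $H^\omega$. If the Chern number is zero, the edge spectrum is dense pure point, with exponentially decaying eigenfunctions. Otherwise it is purely absolutely continuous. In particular, all gaps are localized in (C).

"Almost every $\omega$" cannot be dropped in (L). The direct sum of two one-band models with Chern numbers $\pm1$ is absolutely continuous by Theorem 1(b). We do not treat non-analytic data, hard cuts on the lattice, or the case $d\ge3$, $N\ge2$.

### Method

We fix the energy and regard the wall position $t$ as the spectral parameter. We linearize this problem, following the idea of Virozub–Matsaev and Langer–Markus–Matsaev [12]. The linearization generates a unitary flow on a rank $N$ analytic bundle over $k\mapsto k+s\xi$. This is a form of Aubry duality; compare the centre bundles of [13].

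Section 4 studies such flows. It uses the degree and renormalization ideas of Frączek and Krikorian [14, 15], developed further in [16, 17], together with the theory of Avila, Jitomirskaya and Sadel [18].

## 2. Reduction to a unitary flow

Inner products are antilinear in the first slot, and $D=-i\partial$. After permuting and reflecting coordinates we have $\xi_1>0$. In (C) we rescale $\xi$ and $t$ so that $\xi_1=1$.

Fix $E$ in a gap. In (L) put $\mathcal H=\ell^2(\mathbb Z^d;\mathbb C^M)$ and $A(t)=H_t-E$. In (C) write $X=x+te_1$ and put
$$\mathcal H=L^2(\{\xi\cdot x>0\}),\qquad A(t)=-\Delta+V(x+te_1)-E\;\cong\;H_t-E .$$
In both models let $z=\xi\cdot X-t$. The family $A(t)$ has constant domain and is holomorphic in a strip, with bounded derivative. Constants below are uniform in $t$ and locally uniform in $E$, $\xi$ and $H$.

### 2.1 Monotonicity

**Lemma 2.1.** For large $r$, real $t$ and $u$ in the domain of $A=A(t)$,
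$$\|u\|\le C\|Au\|+C\|\mathbf 1_{|z|\le2r}u\|,\tag{1}$$
$$\|u\|\le C\|Au\|+C\|\partial_\nu u\|_{L^2(z=0)}\quad\text{in (C)},\tag{2}$$
$$\langle u,A'(t)u\rangle\ge c\|u\|^2-C\|Au\|^2.\tag{3}$$

*Proof.* Let $\eta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\eta_\pm=\eta(\pm z/r)$. On the support of $\eta_+$, the operator $A$ is close to a translate of the invertible operator $H-E$. On the support of $\eta_-$, which is empty in (C), the wall is large. Hence $\|\eta_\pm u\|\le C\|A\eta_\pm u\|$, with $C$ independent of large $r$. Since $\|[A,\eta_\pm]u\|\le Cr^{-1}(\|u\|+\|Au\|)$, we get (1). In (L) we have $A'=-w'(z)>0$, so (3) follows from (1).

In (C), rescale $z$ for the rest of this proof so that it is the distance to the boundary. For $v\in H^2\cap H^1_0$ supported in $z\le4r$, and $\rho>0$,
$$\|e^{-\rho z}v\|\le\tfrac{4r}{\pi}\big(\rho^{-1}\|e^{-\rho z}\Delta v\|+\rho^{-1/2}\|\partial_\nu v\|\big).$$
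To see this, fix a tangential frequency of modulus $\mu$. Put $g=e^{-\rho z}v$ and $h=(\partial_z+\rho-\mu)g$. Then $(\partial_z+\rho+\mu)h=e^{-\rho z}\Delta v$ and $h(0)=v'(0)$, so $\|h\|$ is at most the bracket. Also $\|h\|\ge\|g'\|\ge\frac\pi{4r}\|g\|$.

Apply the inequality to $u$ times a cutoff equal to $1$ on $z\le3r$. For large $\rho$ we absorb $V-E$ and obtain
$$e^{-2\rho r}\|\mathbf 1_{z\le2r}u\|\le C(\|Au\|+\|\partial_\nu u\|)+Ce^{-3\rho r}\|u\|_{H^1}.$$
Together with (1), this gives (2). Finally (3) follows from (2) and Rellich's identity
$$\langle u,(\partial_1V)u\rangle=|\xi|^{-1}\|\partial_\nu u\|^2-2\operatorname{Re}\langle Au,\partial_1u\rangle.\qquad\square$$

Let $g=A(t-i\varepsilon)u$, with $0<|\varepsilon|\le\gamma_0$ and $\gamma_0$ small. Taylor's formula and (3) give
$$c\|u\|^2-C\|g\|^2\le\varepsilon^{-1}\operatorname{Im}\langle g,u\rangle\le C\|u\|^2.\tag{4}$$
Since $A(t-i\varepsilon)^*=A(t+i\varepsilon)$, this operator is invertible, and $\|A(t-i\varepsilon)^{-1}\|\le C/|\varepsilon|$.

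Put $A^\flat=A-ie^{-z^2}$. For real $t$ we have $\langle u,e^{-z^2}u\rangle\le\|A^\flat u\|\|u\|$, and likewise for the adjoint. By (1), $A^\flat$ is boundedly invertible for real $t$. After decreasing $\gamma_0$, it is so on the whole strip $|\operatorname{Im}t|\le\gamma_0$.

### 2.2 Linearization in $t$

Fix a small $\gamma<\gamma_0$. On $\mathcal E=L^2(\mathbb R_t;\mathcal H)$ define
$$S=D_t,\qquad\Lambda=\Lambda(S)=(2\cosh\gamma S)^{-1},\qquad P_\pm=e^{\pm\gamma S}\Lambda .$$
Then $P_++P_-=1$. The space $\Lambda\mathcal E$ is the Hardy space of the strip $|\operatorname{Im}t|<\gamma$, and $(e^{aS}f)(t)=f(t-ia)$.

Let $L_a$ be multiplication by $A(t-ia)$, and write $L=L_0$, $L_\pm=L_{\pm\gamma}$. For $f,g\in\Lambda\mathcal E$ put
$$[f,g]=\frac1{2\pi i}\oint\langle f(\bar\tau),A(\tau)^{-1}g(\tau)\rangle\,d\tau .$$
The contour is the positively oriented boundary of $|\operatorname{Im}\tau|<a$, for any $0<a\le\gamma$. Thus $[\Lambda b,\Lambda b']=\langle b,Rb'\rangle$, where
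$$R=\frac1{2\pi i}\big(P_-L_+^{-1}P_+-P_+L_-^{-1}P_-\big).$$

Let $\mu_{t,\varphi}$ be the spectral measure of $A(t)+E$ for $\varphi\in\mathcal H$. Write
$$\mathcal P_\varepsilon\mu(x)=\int\frac{\varepsilon\,d\mu(x')}{(x-x')^2+\varepsilon^2},\qquad F_f(\tau)=\langle f(\bar\tau),A(\tau)^{-1}f(\tau)\rangle .$$

**Lemma 2.2.** Let $e_\varepsilon(t)=\varepsilon\|f(t)\|^2+\varepsilon^{-1}\sum_\pm\|f(t\pm i\varepsilon)-f(t)\|^2$. For $0<\varepsilon\le\gamma/2$,
$$c\,\mathcal P_\varepsilon\mu_{t,f(t)}(E)-Ce_\varepsilon(t)\le\operatorname{Im}F_f(t-i\varepsilon)\le C\,\mathcal P_\varepsilon\mu_{t,f(t)}(E)+Ce_\varepsilon(t).$$
Consequently $R\ge0$. Moreover, if $Z$ is a Lebesgue null Borel subset of the gap, then $\mathbf 1_Z(H_t)=0$ for almost every $t$.

*Proof.* Put $u=A(t-i\varepsilon)^{-1}f(t-i\varepsilon)$. By (4) and Cauchy–Schwarz, $\operatorname{Im}F_f(t-i\varepsilon)$ is comparable to $\varepsilon\|u\|^2$, up to $O(e_\varepsilon)$. Replacing $f(t-i\varepsilon)$ by $f(t)$ preserves this comparison.

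The operators $A(t-i\varepsilon)$ and $A(t)-i\varepsilon$ differ by $O(\varepsilon)$, and both have inverses of norm $O(1/\varepsilon)$. The resolvent identity therefore gives
$$\varepsilon\|A(t-i\varepsilon)^{-1}\varphi\|^2\asymp\varepsilon\|(A(t)-i\varepsilon)^{-1}\varphi\|^2=\mathcal P_\varepsilon\mu_{t,\varphi}(E).$$
This proves the inequalities.

Now $\int\operatorname{Im}F_f(t-i\varepsilon)\,dt=\pi[f,f]$, and $\int e_\varepsilon\,dt=O(\varepsilon)$ by Plancherel. Hence $R\ge0$. Also, the measure $\int\mu_{t,f(t)}\,dt$ has locally bounded Poisson integrals, so it is absolutely continuous in the gap. Take $f=\beta\varphi$, where $\beta=\Lambda\mathbf 1_{[0,1]}$ is strictly positive on $\mathbb R$ and $\varphi$ runs through a countable dense set. This gives the last claim. $\square$

**Lemma 2.3.** Put $\widetilde L=P_-L_++P_+L_-$ and $J=2\pi i(L_+-L_-)$. Then
$$\widetilde LR=0,\qquad RJR=R.\tag{5}$$
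In particular, $\sigma(R)\subset\{0\}\cup[\|J\|^{-1},\infty)$.

*Proof.* The operator $P_+-P_-$ is convolution with a multiple of $\mathrm{p.v.}\,1/\sinh(\pi t/2\gamma)$. Since $A$ is Lipschitz, $[P_\pm,L]$ is bounded, and $P_\pm$ preserve the domain of $L$. On this domain,
$$P_-L_+P_+=P_+L_-P_-,$$
because both sides equal $\Lambda L\Lambda$ on the core $C_c^\infty(\mathbb R)\otimes\operatorname{Dom}A(0)$.

Let $K=2\pi iR$ and $Y=L_+^{-1}P_++L_-^{-1}P_-$. Then $K=L_+^{-1}P_+-P_+Y=P_-Y-L_-^{-1}P_-$. Hence
$$\widetilde LK=P_-P_+-P_-L_+P_+Y+P_+L_-P_-Y-P_+P_-=0 .$$
It follows that $P_\pm(L_+-L_-)K=\pm L_\pm K$. So $K(L_+-L_-)K=P_-K+P_+K=K$, which proves (5). Finally $0\le R\le\|J\|R^2$. $\square$

Thus $\mathcal X=\operatorname{Ran}R$ is closed. Multiplication by $e^{ist}$ preserves $[\cdot,\cdot]$. So the bounded operators
$$G_s=\Lambda^{-1}e^{ist}\Lambda=\Lambda(S)^{-1}\Lambda(S-s)e^{ist}$$
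satisfy $G_s^*RG_s=R$, and
$$e^{isT}R^{1/2}b=R^{1/2}G_sb\tag{6}$$
defines a self-adjoint operator $T$ on $\mathcal X$. Decreasing $\gamma$ changes $(\mathcal X,T)$ only by a canonical unitary, since the Hardy space of a strip is dense in that of a narrower strip.

Let $\nu$ be the spectral measure of $T$ for $R^{1/2}b$, and let $f=\Lambda b$. Then $\int e^{is\lambda}d\nu=(2\pi i)^{-1}\oint e^{is\tau}F_f(\tau)\,d\tau$. Take a Laplace transform in $s$ using a narrow contour, and then widen the contour. This gives
$$\int\frac{d\nu(\lambda)}{\tau-\lambda}=F_f(\tau)+\frac1{2\pi i}\oint_{|\operatorname{Im}\tau'|=\gamma}\frac{F_f(\tau')}{\tau-\tau'}\,d\tau' .$$
The last term is holomorphic in the strip and real on $\mathbb R$.

Write $\nu_{t,\varphi}$ for $\nu$ when $b=\mathbf 1_{[t,t+1]}\varphi$. Lemma 2.2 now gives the basic comparison
$$c\,\mathcal P_\varepsilon\mu_{t,\varphi}(E)-C\varepsilon\|\varphi\|^2\le\mathcal P_\varepsilon\nu_{t,\varphi}(t)\le C\,\mathcal P_\varepsilon\mu_{t,\varphi}(E)+C\varepsilon\|\varphi\|^2.\tag{7}$$

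### 2.3 The edge bundle

Use the variables $(z,X)$ on $\mathcal E$. The operators $L_a$ and $S$ commute with lattice translations of $X$ at fixed $z$. Let $\mathcal E_k$ be the corresponding Bloch fibres. After removing the factor $e^{ik\cdot X}$, they are as follows.

- In (L): $\mathcal E_k=L^2(\mathbb R;\mathbb C^M)$, $\;L=H(k+\xi D_z)+w(z)-E$, $\;S=-D_z$.
- In (C): $\mathcal E_k=L^2(\mathbb R_+\times\mathbb R^d/\mathbb Z^d)$, $\;L=(D_X+k+\xi D_z)^2+V(X)-E$, $\;S=D_{X_1}+k_1$.

In both cases $\operatorname{Dom}L\cap\operatorname{Dom}S$ embeds in the Sobolev space $H^1$, with zero trace in (C). Multiplication by $e^{ist}=e^{is\xi\cdot X}e^{-isz}$ maps $\mathcal E_k$ to $\mathcal E_{k+s\xi}$.

**Proposition 2.4.** The spaces $\mathcal X_k=\operatorname{Ran}R_k$ form an analytic Hermitian bundle of finite rank over $\mathbb T^d$. The group $e^{isT}$ acts through unitary maps $\Gamma_s(k):\mathcal X_k\to\mathcal X_{k+s\xi}$, analytic in $(s,k)$. On a complex neighbourhood of the real $k$, the bundle and these maps are locally Lipschitz in $(E,\xi,H)$. Here $H$ is measured by the supremum of $V$, or of $H(k)$, on a strip.

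*Proof.* The fibres of $L_a$ form an analytic family in $k$. So the bounds on their inverses hold for every real $k$ and persist for nearby complex $k$. Thus $R_k$ is holomorphic, and (5) holds in every fibre.

Move the contour to $a=\gamma/2$, and put $\phi_\pm=e^{\pm aS}\Lambda$. Then
$$2\pi iR=\phi_-L_a^{-1}\phi_+-\phi_+L_{-a}^{-1}\phi_- .$$
The same expression formed with $A^\flat$ vanishes, by Cauchy's theorem. We may therefore replace $L_{\pm a}^{-1}$ by
$$L_{\pm a}^{-1}(L_{\pm a}^\flat-L_{\pm a})(L_{\pm a}^\flat)^{-1}.$$
The operators $\phi_\pm$ map into $\operatorname{Dom}S$. All the inverses preserve $\operatorname{Dom}S$, since the commutators of $L_{\pm a}$ and $L^\flat_{\pm a}$ with $S$ are bounded. Hence each inverse, composed with $\phi_\pm$, maps $\mathcal E_k$ boundedly into $H^1$. The factor $L_{\pm a}^\flat-L_{\pm a}$ is a Gaussian in $z$, so it is compact from $H^1$ to $L^2$. Thus $R_k$ is compact. By Lemma 2.3 it has finite, locally constant rank.

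The forms of $L_{\pm a}$ for $\xi$ and $\xi'$ differ by $O(|\xi-\xi'|)$ on $H^1$. The resolvent identity and the same mapping property show that $R_k$ is Lipschitz in $\xi$. Changes of $E$ and $H$ are bounded perturbations. The range projection of $R_k$ and the root $R_k^{1/2}$ inherit these properties by the Riesz calculus. For $\Gamma_s$, use (6) with vectors $b$ compactly supported in $z$. $\square$

In (L) we also define $\Upsilon_k:\mathcal X_k\to\mathbb C^M$ by
$$\Upsilon_k\sigma=2\int R_k^{1/2}\sigma\,dz=\hat v(0),\qquad v=\Lambda^{-1}R_k^{1/2}\sigma,$$
where $\hat v(s)=\int e^{-isz}v\,dz$. The commutators of $z$ with $L_\pm$ and $P_\pm$ are bounded. So $R_k$ preserves $\operatorname{Dom}z$, and $\Upsilon_k$ is well defined and analytic in $k$.

**Proposition 2.5.** The bundle $\mathcal X$ has rank $N$ and the same first Chern class as the Bloch bundle. If $\xi$ is irrational, then $E\in\sigma(H_t)$ for all $t$.

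*Proof.* By continuity in $\xi$, it suffices to prove the first assertion for $\xi=e_1$. Fix $k_2,\dots,k_d$. Then $A(t)$ becomes an operator on a chain or a half-cylinder, and Section 2.1 still applies. Comparison with $A^\flat$ shows that $A(t)$ is Fredholm. Since $A^\flat$ stays invertible under small exponential weights, $L^2$ solutions with compactly supported right-hand side decay exponentially.

By (3), the poles of $A(t)^{-1}$ are simple. The residue is $\sum\psi\psi^*$, summed over an $A'(t)$-orthonormal basis of the kernel. List the resulting pairs with $t\in[0,1)$ as $(t_j,\psi_j)$, $1\le j\le n$. The residue theorem and the Bloch transform in $X_1$ give
$$[f,f]_k=\sum_{j=1}^n|\langle\psi_j,f(t_j)\rangle|^2 .\tag{8}$$
These $n$ functionals are independent, so $\mathcal X$ has rank $n$.

*Model (L).* By [1, Theorem 1.1], the net number of eigenvalues crossing $E$ upwards in one period is $N$. By (3), all crossings are upwards. Hence $n=N$.

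By (8), the distribution $v$ associated with $\sigma\ne0$ is a nonzero measure
$$v=\sum_jc_j\sum_{m\in\mathbb Z}e^{-ik_1m}\psi_j(m)\,\delta_{m-t_j},$$
and it solves $(H(k+e_1D_z)-E+w)v=0$. Pair this equation with $\Phi(z)=v((-\infty,z))+\frac12v(\{z\})$, take twice the real part and integrate by parts. The self-adjoint convolution $H(k+e_1D_z)-E$ contributes only its boundary term at $+\infty$. We obtain
$$\langle\Upsilon_k\sigma,(H(k)-E)\Upsilon_k\sigma\rangle=\int\langle\Phi,w'\Phi\rangle\,dz<0 .$$
So $\Upsilon_k$, followed by the projection onto the bands below $E$, is injective. It is therefore a bundle isomorphism.

*Model (C).* Complex conjugation commutes with $R$ and maps $\mathcal X_k$ antilinearly onto $\mathcal X_{-k}$. So the first Chern class vanishes. It remains to show that $n=N$.

Work in the coordinate $X$, and extend Dirichlet eigenfunctions of energy $E$ by zero. The form of $H-E$ vanishes between any two of them, because the one with smaller support is a test function for the other. Hence the form of $H(k)-E$ vanishes on the span of the functions
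$$\Psi_j=\sum_me^{ik_1m}\psi_j(\cdot-me_1).$$
These functions are independent: their normal derivatives jump by $\partial_1\psi_j$ at $X_1=t_j$, and (2) applies. Their span meets the positive spectral subspace of $H(k)-E$ trivially, so $n\le N$.

Suppose that $n<N$. Choose $g\neq0$ in the negative spectral subspace, orthogonal to all $\Psi_j$. Put $\phi=(H(k)-E)^{-1}g$, so that $\langle g,\phi\rangle<0$. Let $\phi_t$ solve $(H-E)\phi_t=g$ on $X_1>t$, with zero boundary value and with $\phi_t-\phi$ decaying. It is meromorphic in $t$. Its residues vanish by the choice of $g$, so it is smooth in $t$. The function $m(t)=\int_{X_1>t}\bar g(\phi_t-\phi)$ is $1$-periodic. Since $\partial_t\phi_t=-\partial_1\phi_t$ on the boundary, Green's formula gives
$$m'(t)=\int_{X_1=t}\big(\bar g\phi-|\partial_1\phi_t|^2\big).$$
The integral of this over a period is negative, a contradiction.

Finally let $\xi$ be irrational. Conjugation by $e^{in\cdot k}$ shifts $T$ by $\xi\cdot n$, so $\sigma(T)=\mathbb R$. If $A(t)$ were invertible, every $F_f$ would be holomorphic near $t$, and then $t\notin\sigma(T)$. $\square$

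## 3. Spectral consequences and proof of Theorem 1

Let $\xi$ be irrational. Call $E$ *tame* if $\mathcal X=\mathcal X^{\rm ac}\oplus\mathcal X^{\rm pp}$ is an orthogonal sum of invariant analytic subbundles with the following two properties.

1. Analytic sections of $\mathcal X^{\rm ac}$ have spectral measures with bounded density.
2. The bundle $\mathcal X^{\rm pp}$ has an analytic orthonormal frame $(\sigma_a)$ with $T\sigma_a=\lambda_a\sigma_a$. Distinct numbers $\lambda_a+\xi\cdot n$ with $|n|\le\ell$ are at least $e^{-o(\ell)}$ apart.

**Lemma 3.1.** For every $t$, the tame energies carry no singular continuous spectral measure of $H_t$, and eigenfunctions at tame energies decay exponentially. The tame energies with $\mathcal X^{\rm ac}=0$ carry only point spectrum. Those with $\mathcal X^{\rm pp}=0$ carry only absolutely continuous spectrum.

*Proof.* Let $\varphi$ have compact support, and write $\mu=\mu_{t,\varphi}$, $\nu=\nu_{t,\varphi}$. The section $R^{1/2}\mathbf 1_{[t,t+1]}\varphi$ is analytic. The sections $e^{-in\cdot k}\sigma_a$ form an orthonormal eigenbasis of $T$ on $\mathcal X^{\rm pp}$, with eigenvalues $\lambda_a+\xi\cdot n$. So $\nu$ is the sum of a measure with bounded density and a point measure $\nu^{\rm pp}$. The terms with $|n|>\ell$ contribute mass at most $Ce^{-2c\ell}$ to $\nu^{\rm pp}$.

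Multiplying (7) by $\varepsilon$ and letting $\varepsilon\to0$ gives
$$\mu(\{E\})\asymp\nu(\{t\})=\sum_{\lambda_a+\xi\cdot n=t}\big|\langle R^{1/2}e^{-in\cdot k}\sigma_a,\mathbf 1_{[t,t+1]}\varphi\rangle\big|^2 .\tag{9}$$
The sum has at most $N$ terms. By Paley–Wiener, $R^{1/2}e^{-in\cdot k}\sigma_a$ decays exponentially in $|X-n|$. Taking $\varphi$ supported in unit balls proves the decay of eigenfunctions.

Suppose now that $E$ is not an atom of $\mu$. Then $t$ is not an atom of $\nu$. Let $\delta_\ell$ be the distance from $t$ to the atoms with $|n|\le\ell$. If $\delta_\ell<e^{-c\ell/3}$ for all large $\ell$, the separation property forces the nearest atom to be eventually constant, hence equal to $t$. This is impossible. So $\delta_\ell\ge e^{-c\ell/3}$ for infinitely many $\ell$. For these $\ell$, and $\varepsilon=e^{-c\ell}$,
$$\mathcal P_\varepsilon\nu^{\rm pp}(t)\le C\varepsilon\delta_\ell^{-2}+C\varepsilon^{-1}e^{-2c\ell}\longrightarrow0 .$$
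By (7), $\liminf_{\varepsilon\to0}\mathcal P_\varepsilon\mu(E)$ is finite, and it is zero if $\mathcal X^{\rm ac}=0$.

By the de la Vallée Poussin theorem, this lower limit is positive $\mu$-almost everywhere, and infinite almost everywhere for the singular part of $\mu$. Together with (9), this proves all the claims. $\square$

**Lemma 3.2.** Let $\Gamma_s$ be an analytic unitary flow over $k\mapsto k+s\xi$ on an analytic Hermitian bundle. Suppose that there are arbitrarily small $y\in\mathbb R^d$ for which $\sup_k\|\Gamma_s(k+iy)\|$ decays exponentially as $s\to+\infty$. Then analytic sections have spectral measures with bounded continuous density.

*Proof.* The Fourier transform of the spectral measure of $\sigma$ is $\int\langle\sigma(\bar k+s\xi),\Gamma_s(k)\sigma(k)\rangle\,dk$. Shifting the contour by $iy$ shows that it decays exponentially. $\square$

*Proof of Theorem 1.* The gap is filled by Proposition 2.5.

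(a) The line bundle $\mathcal X$ is trivial. Approximating a continuous unit section, projecting and normalizing gives an analytic unit section. In this frame $T=i\xi\cdot\nabla_k+b(k)$, with $b$ real-analytic. By the condition on $\xi$, Fourier series give a real-analytic solution of
$$\xi\cdot\nabla h=b-\hat b(0).$$
Then $e^{ih}$ is an eigensection with eigenvalue $\hat b(0)$. So every $E$ in the gap is tame with $\mathcal X^{\rm ac}=0$, and Lemma 3.1 applies. The sum (9) has at most one term, which gives simplicity. All bounds are locally uniform in $E$, which gives the uniform decay estimate.

(b) Extend the flow to an analytic unitary connection, with curvature $F$. The Chern class is a nonzero integer matrix and $\xi$ is irrational. So $F(\xi,e_j)$ has nonzero mean for some $j$.

Up to parallel transport along the two segments $ye_j$, the maps $\Gamma_s(k+ye_j)$ and $\Gamma_s(k)$ differ by the holonomy factor
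$$\exp\Big(\pm i\int_0^y\!\!\int_0^sF(\xi,e_j)(k+s'\xi+y'e_j)\,ds'\,dy'\Big).$$
This identity continues to small imaginary $y$. By unique ergodicity, the double integral is $sy$ times the mean, plus $o(s)$. So Lemma 3.2 applies, and every $E$ is tame with $\mathcal X^{\rm pp}=0$. $\square$

## 4. One-frequency unitary cocycles

Let $\alpha$ be irrational and let $U:\mathbb R/\mathbb Z\to\mathrm U(N)$ be analytic. Write $U_n(x)=U(x+(n-1)\alpha)\cdots U(x)$ and $U_{-n}(x)=U_n(x-n\alpha)^{-1}$. Put $\mathsf D_n=-\frac inU_n^{-1}U_n'$. For $n>0$,
$$\mathsf D_n(x)=\frac1n\sum_{j=0}^{n-1}b_j(x),\qquad b_j(x)=U_j(x)^{-1}\mathsf D_1(x+j\alpha)U_j(x).$$
By the ergodic theorem for the skew product, $\mathsf D_n\to\mathsf D$ almost everywhere and in $L^2$ as $n\to\pm\infty$. The limit is Hermitian, and $U(x)\mathsf D(x)=\mathsf D(x+\alpha)U(x)$. Its distinct eigenvalues $d_j$ are therefore constant. We call them the *slopes*.

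**Lemma 4.1.** Suppose that $\mathsf D_n(x_0)\to\mathsf D(x_0)$ as $n\to\pm\infty$. Let $\widetilde U_n$ be the iterates of a cocycle $\widetilde U=U+O(q^{-2})$, on a strip, with frequency $\alpha+u/q^2$. As $q\to\infty$,
$$\widetilde U_n(x_0+\zeta/q)=U_n(x_0)\exp\Big(i\Big(\frac{\zeta n}q+\frac{un^2}{2q^2}\Big)\mathsf D(x_0)\Big)+o(1),$$
uniformly for bounded $n/q$ and bounded $\zeta,u\in\mathbb C$.

*Proof.* For $n>0$, the left side is $U_n(x_0)$ times the ordered product of the factors
$$1+iq^{-1}(\zeta+uj/q)\,b_j(x_0)+O(q^{-2}).$$
Group them into blocks of length about $\delta q$. The block starting at $j$ equals $1+i\delta(\zeta+uj/q)\mathsf D(x_0)+O(\delta^2)+o(1)$. Let $q\to\infty$ and then $\delta\to0$. Negative $n$ are treated in the same way. $\square$

**Theorem 4.2.** The eigenprojections $Q_j$ of $\mathsf D$ are analytic, and $d_j\in2\pi\mathbb Q$. For small real $y$, any $\eta>0$ and large $n$, we have on $\operatorname{Im}z=y$
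$$\|U_n(z)Q_j(z)\|\le e^{n(-d_jy+\eta)},\qquad\|Q_j(z)U_n(z)^{-1}\|\le e^{n(d_jy+\eta)}.\tag{10}$$

*Proof.* Let $\mathcal L_1(y)\ge\dots\ge\mathcal L_N(y)$ be the Lyapunov exponents of $U(\cdot+iy)$. We use two facts from [18, Theorems 1.2–1.4 and §3].

- The sums $\mathcal L_1+\dots+\mathcal L_m$ are convex and piecewise affine in $y$, with slopes in $(2\pi/N!)\mathbb Z$.
- Where such a sum is affine and $\mathcal L_m>\mathcal L_{m+1}$, there is a dominated splitting of index $m$, holomorphic in $z$.

All exponents vanish at $y=0$, so they are linear on some interval $[0,y_0]$. The projections $\widetilde Q_j(z)$ belonging to the distinct exponents are thus holomorphic on $0<\operatorname{Im}z<y_0$.

Let $q$ be a continued fraction denominator of $\alpha$, and let $x_0$ be a typical point. Write any $x$ as $x_0+m\alpha+\zeta_0/q$ modulo $1$, with $0\le m<q$ and $|\zeta_0|\le2$. Put $\mathsf D^q(x)=U_m(x_0)\mathsf D(x_0)U_m(x_0)^{-1}$. Lemma 4.1, applied to $U_{n+m}U_m^{-1}$, gives
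$$U_n(x+\zeta/q)=U_n(x)e^{i\zeta n\mathsf D^q(x)/q}+o(1),\qquad0\le n\le2q,\ |\zeta|\le2,$$
uniformly in $x$. Differentiating in $\zeta$ shows that both $\mathsf D_q$ and $\mathsf D_{2q}$ equal $\mathsf D^q+o(1)$. Since
$$2\mathsf D_{2q}(x)=\mathsf D_q(x)+U_q(x)^{-1}\mathsf D_q(x+q\alpha)U_q(x),$$
the unitary $U_q(x)$ intertwines $\mathsf D^q(x)$ and $\mathsf D^q(x+q\alpha)$ up to $o(1)$.

So, with respect to the eigenspaces of $\mathsf D^q$, the map $U_q(x+i/q)$ is within $o(1)$ of a block diagonal map whose blocks are $e^{-d_j}$ times unitaries. Dominated splittings are stable, by the graph transform along each orbit. It follows that the exponents are $-d_jy$, and that $\widetilde Q_j(x+i/q)$ is uniformly $o(1)$-close to the $j$-th eigenprojection of $\mathsf D^q(x)$. Therefore $\widetilde Q_j(\cdot+i/q)\to Q_j$ in $L^2$.

Thus $Q_j$ has the Fourier coefficients of the holomorphic function $\widetilde Q_j$, and those of negative index decay exponentially. Since $Q_j$ is Hermitian, so do those of positive index. This proves analyticity.

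For $y>0$, (10) follows from the uniform upper bound in the subadditive ergodic theorem for uniquely ergodic systems. For $y<0$, use $U(\bar z)^*=U(z)^{-1}$. $\square$

**Lemma 4.3.** The pairs $(\alpha,U)$, with $U$ bounded and holomorphic on a fixed strip, can be divided into countably many classes with the following property. On each class the slopes are constant, and the $Q_j$ are Lipschitz in $(\alpha,U)$ for the supremum norm on some strip.

*Proof.* We may assume that there are at least two slopes. Let $g$ be their minimal distance. A class is specified by:

- the slopes;
- a rational $y>0$;
- an integer bound for $U$ and the $Q_j$ on $|\operatorname{Im}z|\le2y$;
- one $n$ for which (10) holds with $\eta=gy/4$.

Take two members of a class at distance $\delta$, and mark the second with hats. For $j\ne l$ put $M=Q_j\widehat Q_l$. On $\operatorname{Im}z=y$,
$$M(z+n\alpha)=U_n(z)M(z)\widehat U_n(z)^{-1}+O(\delta).$$
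By (10), either this map or its inverse contracts by the factor $e^{-ngy/2}$. Hence $M=O(\delta)$ on that line, and so is
$$Q_j-\widehat Q_j=\sum_{l\ne j}(Q_j\widehat Q_l-Q_l\widehat Q_j).$$
Reflection and the maximum principle extend the bound to $|\operatorname{Im}z|\le y$. $\square$

Call a cocycle *strongly reducible* if there are an analytic unitary function $W$ and a real diagonal matrix $\vartheta$ such that
$$U(x)W(x)=W(x+\alpha)e^{2\pi i\vartheta},\qquad\operatorname{dist}(\vartheta_a-\vartheta_b+n\alpha,\mathbb Z)\ge c|n|^{-3}\quad(n\ne0,\text{ all }a,b).\tag{11}$$

**Theorem 4.4.** Let $U^\alpha$ be Lipschitz in $\alpha$ for the supremum norm on a strip. For almost every $\alpha$, the restriction of the cocycle to $\ker\mathsf D$ is strongly reducible.

*Proof.* Suppose that this fails on a set $\mathcal A$ of positive outer measure. By Lemma 4.3 we may shrink $\mathcal A$ so that $\ker\mathsf D$ has an analytic orthonormal frame that is Lipschitz in $\alpha\in\mathcal A$. We may therefore assume that $\mathsf D=0$ on $\mathcal A$.

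Let $\alpha_0\in\mathcal A$ be a density point, let $p/q$ run through its convergents, and let $x_0$ be typical for $\alpha_0$. Write $\alpha=p/q+u/q^2$. The set $\mathcal A_q$ of those $u\in[-1,1]$ with $\alpha\in\mathcal A$ has outer measure tending to $2$.

*Step 1: rescaling.* Consider functions $\sigma:\mathbb R^2\to\mathbb C^N$ satisfying
$$\sigma(s-n,y+l)=U_n^\alpha(y-\alpha s)\,\sigma(s,y),\qquad n,l\in\mathbb Z.\tag{12}$$
Choose $p',q'$ with $qp'-pq'=1$ and $r=q'/q\in[0,1)$. Introduce coordinates $\theta$ by $(s,y)=(0,x_0)+\theta_1(q,p)+\theta_2(q',p')$. Then
$$q(\partial_s+\alpha\partial_y)=\Omega\cdot\partial_\theta,\qquad\Omega=(1-ru,\,u).$$
Condition (12) becomes $\sigma(\theta+m)=M_m(\theta)\sigma(\theta)$ for $m\in\mathbb Z^2$, where
$$M_m(\theta)=U^\alpha_{-qm_1-q'm_2}\Big(x_0+\frac{(1-ru)\theta_2-u\theta_1}q\Big).$$

By Lemma 4.1, along a subsequence each $M_m$ converges to a constant unitary matrix. The convergence is uniform for $u\in\mathcal A_q$ and bounded complex $\theta$.

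The Lipschitz constants in $u$ tend to zero as well. The dependence through the base point and the frequency is holomorphic, so Lemma 4.1 and Cauchy's estimate apply to it. The dependence through the function $U^\alpha$ contributes $O(|m|/q)$. For all $m$, estimating factor by factor bounds $M_m^{\pm1}$ and their Lipschitz constants by $Ce^{C|m|}$.

The limits form a representation of $\mathbb Z^2$. Write it as $e^{im\cdot\Theta}$, where $\Theta_1,\Theta_2$ are commuting Hermitian matrices with spectra in $[0,2\pi)$. We may also assume that $r$ converges.

*Step 2: an almost flat frame.* Put
$$Z(\theta)=\sum_{m\in\mathbb Z^2}e^{-(\theta+m)^2}M_m(\theta)^{-1}e^{i(\theta+m)\cdot\Theta}.$$
The cocycle identity shows that the columns of $Z$ satisfy (12). By dominated convergence, $Z$ tends to $e^{i\theta\cdot\Theta}$ times a scalar function that is positive on $\mathbb R^2$. So the unitary frame $Z(Z^*Z)^{-1/2}$ tends to $e^{i\theta\cdot\Theta}$ on a fixed complex neighbourhood of $[0,1]^2$, in Lipschitz norm with respect to $u$.

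In this frame, $\Omega\cdot D_\theta$ becomes
$$\Omega\cdot D_\theta+K_0+f_0(\theta),\qquad K_0=\Omega\cdot\Theta,$$
acting on $\mathbb Z^2$-periodic functions. Here $f_0$ is Hermitian and $|f_0|_h\to0$ for some $h>0$, where
$$|f|_h=\sum_me^{h|m|}\big(\sup\nolimits_u\|\hat f(m)\|+\operatorname{Lip}_u\hat f(m)\big).$$

*Step 3: small divisors.* Let $K(u)$ be Hermitian and close to $K_0$ in Lipschitz norm, with ordered eigenvalues $\lambda_a(u)$. Consider the divisors
$$2\pi m\cdot\Omega+\lambda_a-\lambda_b,\qquad m\cdot\Omega=m_1+u(m_2-rm_1),\quad m\ne0 .$$
The functions $\lambda_a-\lambda_b$ are uniformly bounded and uniformly Lipschitz. So there is $m_0$ such that, for $|m|>m_0$, each divisor either has modulus at least $1$ or expands distances in $u$.

For $0<|m|\le m_0$, the divisors of $K_0$ have the form $\Omega\cdot(2\pi m+\Theta^a-\Theta^b)$, with joint eigenvalues $\Theta^a\in[0,2\pi)^2$. These are finitely many nonzero affine functions of $u$. Fix an interval $I\subset[-1,1]$ on which they stay away from zero for large $q$.

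Thus, for small $\kappa$, requiring that every divisor has modulus at least $\kappa|m|^{-3}$ removes outer measure at most $C\kappa$ from $I$.

*Step 4: KAM iteration.* Let $h_j=h(1+2^{-j})/2$. Given $K_j$ and $f_j$, impose the condition of Step 3 with $\kappa2^{-j}$. Put $\tilde f=f_j-\hat f_j(0)$, and solve
$$[\Omega\cdot D_\theta+K_j,\,Y]=-\tilde f,\qquad\hat Y(0)=0 .$$
Then $Y$ is skew-Hermitian. The operator $(2\pi m\cdot\Omega+\operatorname{ad}K_j)^{-1}$ has Lipschitz norm at most $C4^j\kappa^{-2}|m|^7$. Hence $|Y|_{h_{j+1}}\le C^{j+1}\kappa^{-2}|f_j|_{h_j}$.

Conjugation by $e^Y$ produces $K_{j+1}=K_j+\hat f_j(0)$ and
$$f_{j+1}=(e^{-Y}f_je^Y-f_j)-\int_0^1(e^{-sY}\tilde fe^{sY}-\tilde f)\,ds .$$
So $|f_{j+1}|_{h_{j+1}}\le C^{j+1}\kappa^{-2}|f_j|_{h_j}^2$. For large $q$ the iteration converges, and all $K_j$ stay close to $K_0$. Impose the condition of Step 3 once more on the limit $K_\infty$.

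If $\kappa$ is small, the total outer measure removed is less than $|I|/2$. For large $q$, some $u\in\mathcal A_q\cap I$ therefore survives. Diagonalizing $K_\infty(u)$ gives an analytic orthonormal frame $\sigma_a$ satisfying (12) and $\Omega\cdot D_\theta\sigma_a=\lambda_a\sigma_a$. The columns $\sigma_a(0,\cdot)$ satisfy (11), with $\vartheta_a=-\lambda_a/2\pi q$. This contradicts $\alpha\in\mathcal A$. $\square$

## 5. Proof of Theorem 2

Let $d=2$ and $\alpha=\xi_2/\xi_1$. Choose an analytic orthonormal frame of $\mathcal X$ over the circle $k=(0,2\pi x)$. In this frame, the return map $\Gamma_{2\pi/\xi_1}$ is an analytic cocycle $(\alpha,U)$. For nearby parameters, project the frame and orthonormalize it. By Proposition 2.4, $U$ is then locally Lipschitz in $(E,\alpha,H)$.

Transporting the splitting of Theorem 4.2 along the flow gives an invariant analytic splitting $\mathcal X=\bigoplus_j\mathcal X^j$. By (10), Lemma 3.2 applies to each block of nonzero slope. If the block of slope zero satisfies (11), then
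$$\sigma_a\big((0,2\pi x)+s\xi\big)=e^{-is\xi_1\vartheta_a}\,\Gamma_sW_a(x)$$
defines a frame of eigensections with the required separation. In that case $E$ is tame.

By Theorem 4.4, this happens for each $E$ and almost every $\alpha$. The condition is Borel in the parameters. Indeed, $\mathsf D=\lim\mathsf D_n$ is Borel. For fixed $\dim\ker\mathsf D$, consider isometries $W$ of that rank satisfying (11); their range automatically lies in $\ker\mathsf D$. By Montel's theorem, the existence of such a $W$ with a prescribed strip, bound and constant $c$ is a closed condition.

By Fubini's theorem, for almost every $\xi$, almost every $E$ is tame. By Lemma 2.2, the remaining energies have zero spectral measure for almost every $t$. Lemma 3.1 completes the proof. $\square$

## 6. Proof of Theorem 3

The bundle $\mathcal X$ is obtained by gluing with $U$. Its Chern number is therefore, up to sign, the winding number of $\det U$, which is $\operatorname{tr}\mathsf D/2\pi$. We show that $\mathsf D$ is almost surely scalar. The mechanism is that a generic perturbation scatters between blocks of different slopes.

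For $\sigma\in\mathcal X_k$ put $u=R_k^{1/2}\sigma$ and $v=\Lambda^{-1}u$. The vector $v$ need not lie in $\mathcal E_k$, but its spectral pieces for $S$ on bounded intervals do. Since $RG_s=G_{-s}^*R$, the flow acts by
$$v\mapsto e^{ist}v,\qquad u\mapsto u_s=e^{ist}\Lambda(S+s)\Lambda(S)^{-1}u.\tag{13}$$

Fix $E$ and an irrational $\xi$. Let $B$ lie in the complex span of the $B_j$. Call the medium *$B$-transparent* if
$$\sup\big|\langle v,\mathbf 1_{[-s,0]}(S)Bv'\rangle\big|<\infty .\tag{14}$$
The supremum is over $s>0$, over $k$, and over unit vectors $\sigma,\sigma'\in\mathcal X_k$ in blocks of different slopes. The set of such $B$ is a complex vector space.

**Lemma 6.1.** Let $B=B_j$. For all but countably many $\lambda$ with $E$ in a gap of $H+\lambda B$, the medium $H+\lambda B$ is $B$-transparent.

*Proof.* All but countably many $\lambda$ are accumulation points of their own class in Lemma 4.3. Assume that $0$ is such a point. Along a sequence $\lambda\to0$, the block projections then differ from those at $0$ by $O(\lambda)$.

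Let $u$ come from a unit vector in one block at $0$. Let $u'$ come from a unit vector in a different block at $\lambda$. Below, $J$ and $\widetilde L$ refer to $\lambda=0$. By (5), $R^{1/2}JR^{1/2}$ is the projection onto $\mathcal X$. Hence $\langle u_s,Ju'_s\rangle=O(\lambda)$, uniformly in $s$.

Put $\Sigma=P_+-P_-=\tanh\gamma S$ and $\widetilde B=\Lambda B\Lambda^{-1}$. We have
$$\Sigma J+J\Sigma=4\pi i(\widetilde L^*-\widetilde L),\qquad\widetilde Lu_s=0,\qquad(\widetilde L+\lambda\widetilde B)u'_s=0 .$$
Since $J$ commutes with $e^{ist}$, (13) gives
$$\frac d{ds}\langle u_s,Ju_s'\rangle=-\gamma\langle u_s,(\Sigma J+J\Sigma)u'_s\rangle=-4\pi i\gamma\lambda\,\langle u_s,\widetilde Bu'_s\rangle .$$
Integrate, divide by $\lambda$, and let $\lambda\to0$. We find that
$$\int_0^s\langle u_\tau,\widetilde Bu'_\tau\rangle\,d\tau=\int_0^s\langle v,\Lambda(S+\tau)^2Bv'\rangle\,d\tau$$
is uniformly bounded. This gives (14), because
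$$\int_0^s\Lambda(x+\tau)^2d\tau=\frac1{2\gamma}\mathbf 1_{[-s,0]}(x)+O\big(\Lambda(x)^2+\Lambda(x+s)^2\big).\qquad\square$$

**Lemma 6.2.** If the medium is $B_j$-transparent for every $j$, then $\mathsf D$ is scalar.

*Proof in (L).* By (13), $\hat v(\tau)=\Upsilon\Gamma_\tau\sigma$. So the quantity in (14) equals
$$\frac1{2\pi}\int_0^s\langle\Upsilon\Gamma_\tau\sigma,\,B(k+\tau\xi)\,\Upsilon\Gamma_\tau\sigma'\rangle\,d\tau .$$
Suppose that there are blocks $j\ne l$. For a constant matrix $e$, put $M=Q_j\Upsilon^*e\,\Upsilon Q_l$. By (10), Lemma 3.2 applies to $\operatorname{Hom}(\mathcal X^l,\mathcal X^j)$. So $M$ has a continuous spectral density.

Transparency for $B=e^{in\cdot k}e$ says that $e^{in\cdot k}M$ has bounded time integrals. Its spectral density therefore vanishes at $0$. Hence the density of $M$ vanishes on the dense set $\xi\cdot\mathbb Z^2$, and $M=0$.

Since $e$ is arbitrary, analyticity forces $\Upsilon Q_j\equiv0$ or $\Upsilon Q_l\equiv0$. Then $\hat v\equiv0$ on a whole block, a contradiction. $\square$

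*Proof in (C).* Here $\operatorname{tr}\mathsf D=0$. If $\mathsf D\ne0$, there are blocks of positive and of negative slope. Let $U^\pm$ be their cocycles in analytic orthonormal frames.

*Step 1: Fourier coefficients.* Write $v=\sum_{p\in k+2\pi\mathbb Z^2}v_p(z)e^{ip\cdot X}$. For $\sigma$ in the block $\pm$ over $(0,2\pi y)$, define $\Upsilon^\pm(y)\sigma=v_{(0,2\pi y)}$.

Conjugating $R_k$ by a translation of $X$ amounts to translating $V$. So this conjugation extends to small complex translations. The range of $R_k$ is spanned by the images of trigonometric polynomials in $X$. Hence $\|u_p\|\le Ce^{-c|p|}$, also for $k$ near the real space. The equation $\widetilde Lu=0$ reads
$$((p+\xi D_z)^2-E)u_p=-(\Lambda V\Lambda^{-1}u)_p,$$
and it gives exponential decay in $H^4(\mathbb R_+)$ as well.

Thus $\Upsilon^\pm(y)$ is holomorphic in a strip, has values in $H^4\cap H_0^1$, and decays exponentially in $\operatorname{Re}y$. Let $\mathsf n^\pm(y)$ be the row vector $\partial_z\Upsilon^\pm(y)|_{z=0}$.

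For $\sigma$ over $(0,2\pi x)$ and $p=2\pi(-n,x+l)$, formula (13) gives
$$v_p=e^{2\pi inz}\,\Upsilon^\pm(x+l+n\alpha)\,U_n^\pm(x)\,\sigma .$$

*Step 2: a variance.* For $\delta\in\mathbb R$, define a unitary operator on periodic matrix functions by
$$(\mathcal K_\delta M)(x)=U^+(x+\delta)^{-1}M(x+\alpha)U^-(x).$$
A contour shift and (10) give $|\langle M,\mathcal K_\delta^nM\rangle|\le Ce^{-c|n|}\|M\|^2_{\rm strip}$, uniformly in $\delta$. Therefore
$$\mathcal V(\delta,M)=\sum_{n\in\mathbb Z}\langle M,\mathcal K_\delta^nM\rangle=\lim_{m\to\infty}\frac1m\Big\|\sum_{n=0}^{m-1}\mathcal K_\delta^nM\Big\|^2$$
is continuous in $(\delta,M)$.

Take $B=e^{2\pi i(-gX_1+hX_2)}$ with integers $g,h$, and put $\delta=h+g\alpha$. By Step 1, (14) says that the sums $\sum_{n=0}^{m-1}\mathcal K_\delta^nM_{g,\delta}$ are bounded, where
$$M_{g,\delta}(x)=\sum_{l\in\mathbb Z}\Upsilon^+(x+l+\delta)^*\,e^{-2\pi igz}\,\Upsilon^-(x+l).$$
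So $\mathcal V(\delta,M_{g,\delta})=0$.

*Step 3: high frequencies see the boundary.* Let $g\to\infty$ in such a way that $h+g\alpha$ tends to a given real number $\delta$. Integration by parts in $z$ gives, uniformly on a strip,
$$(2\pi ig)^3M_{g,h+g\alpha}\to2N_\delta,\qquad N_\delta(x)=\sum_l\mathsf n^+(x+l+\delta)^*\,\mathsf n^-(x+l).$$
Hence $\mathcal V(\delta,N_\delta)=0$ for every $\delta$. Integrate this over $\delta\in\mathbb R$ and unfold the sums, which converge absolutely. We obtain
$$\sum_{n,l\in\mathbb Z}\overline{r^+_{n,l}}\;r^-_{n,l}=0,\qquad r^\pm_{n,l}=\int_{\mathbb R}\mathsf n^\pm(y+n\alpha+l)\,U_n^\pm(y)\,\mathsf n^\pm(y)^*\,dy .$$

Each $r^\pm$ is a diagonal matrix coefficient of a unitary representation of $\mathbb Z^2$. It decays exponentially in $|n\alpha+l|$. Since the slopes are nonzero, a contour shift and (10) show that it also decays exponentially in $|n|$. So the $r^\pm$ are the Fourier coefficients of nonnegative real-analytic functions $\varrho_\pm$ on a torus, and $\int\varrho_+\varrho_-=0$. One of these functions must vanish identically. Thus $\mathsf n^+\equiv0$ or $\mathsf n^-\equiv0$.

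By (13), every $u\in\mathcal E$ coming from a section of that block has zero normal derivative. Then (2) and (5) give
$$\|u\|\le C\|Lu\|=C\|(L-\widetilde L)u\|\le C'\gamma\|u\|,$$
with $C'$ independent of $\gamma$. For small $\gamma$ this is a contradiction. $\square$

*Proof of Theorem 3.* Fix $E$ and an irrational $\xi$. Transparency is a Borel condition, since the block projections are Borel functions of the parameters. By Lemma 6.1, the set of $\omega$ for which $B_j$-transparency fails meets each line in the $j$-th direction in a countable set. It is therefore null.

By Lemma 6.2 and Fubini's theorem, for almost every $(\omega,\xi)$ the matrix $\mathsf D$ is scalar at almost every energy in the gaps. By Proposition 2.5, it is zero exactly when the Chern number of the gap is zero.

By Section 5, almost every energy in the gaps is then tame. We have $\mathcal X^{\rm ac}=0$ if the Chern number is zero, and $\mathcal X^{\rm pp}=0$ otherwise. Lemmas 2.2 and 3.1 give the spectral type for almost every $t$, and Proposition 2.5 shows that the gaps are filled. $\square$

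## References

1. C. Gómez Araya, D. Gontier, H. Van Den Bosch, *Edge states for tight-binding operators with soft walls*, arXiv:2403.02462.
2. D. Gontier, *Spectral properties of periodic systems cut at an angle*, C. R. Math. 359 (2021).
3. R. Hempel, M. Kohlmann, *Spectral properties of grain boundaries at small angles of rotation*, arXiv:1009.4039.
4. P. Amenoagbadji, M. I. Weinstein, *Continuum honeycomb Schrödinger operators with incommensurate line defects*, arXiv:2604.16712.
5. A. Bols, A. H. Werner, *Absolutely continuous edge spectrum of Hall insulators on the lattice*, Ann. Henri Poincaré 23 (2022).
6. A. Drouot, J. Shapiro, X. Zhu, *Absolutely continuous spectrum for truncated topological insulators*, arXiv:2410.02157.
7. S. Becker, M. Yang, *Don't mind the gap: absolutely continuous edge spectrum in a mobility gap*, arXiv:2609.25000.
8. J. Fröhlich, G. M. Graf, J. Walcher, *On the extended nature of edge states of quantum Hall Hamiltonians*, Ann. Henri Poincaré 1 (2000).
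9. B. Khoruzhenko, L. Pastur, *The localization of surface states: an exactly solvable model*, Phys. Rep. 288 (1997).
10. S. Jitomirskaya, I. Kachkovskiy, *All couplings localization for quasiperiodic operators with monotone potentials*, J. Eur. Math. Soc. 21 (2019).
11. H. Cao, *Arithmetic localization for quasiperiodic long-range operators with monotone potentials*, arXiv:2610.39448.
12. A. I. Virozub, V. I. Matsaev, Funct. Anal. Appl. 8 (1974), 1–9; H. Langer, A. Markus, V. Matsaev, *Self-adjoint analytic operator functions and their local spectral function*, J. Funct. Anal. 235 (2006).
13. X. Li, Z. Wang, J. You, Q. Zhou, *Transfer operators, canonical center dynamics, and spectral applications for long-range operators*, arXiv:2606.29154.
14. K. Frączek, *On cocycles with values in the group SU(2)*, Monatsh. Math. 131 (2000).
15. R. Krikorian, *Global density of reducible quasi-periodic cocycles on $\mathbb T^1\times SU(2)$*, Ann. of Math. 154 (2001).
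16. N. Karaliolios, *Global aspects of the reducibility of quasiperiodic cocycles in semisimple compact Lie groups*, arXiv:1505.04562.
17. X. Hou, Y. Pan, Q. Zhou, *Dynamical classification of analytic one-frequency quasi-periodic SO(3,ℝ)-cocycles*, arXiv:2311.17537.
18. A. Avila, S. Jitomirskaya, C. Sadel, *Complex one-frequency cocycles*, J. Eur. Math. Soc. 16 (2014), arXiv:1306.1605.
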